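# Proof of a Diverging Localization Length in a 2D System with Random Magnetic Flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an electron hopping on the square lattice with independent random fluxes has a critical energy $E_c\in(-4,0]$, for every amplitude of the randomness. All states with $|E|>|E_c|$ are exponentially and dynamically localized, and the localization length, defined by a finite-size criterion, diverges as $E\to E_c$. At the band center the Green's function of the infinite plane cannot decay faster than a power, and the eigenfunction correlator violates every stretched-exponential bound. Away from the band center the density of states is bounded, by a Wegner estimate linear in both volume and energy width. We do not decide whether $E_c=0$.

PACS numbers: 72.15.Rn, 71.55.Jv, 73.40.Hm

---

The half-filled Landau level poses a basic question about localization in two dimensions. Scaling theory predicts that a random potential localizes every state [1], whereas a strong uniform field leaves a critical energy in each Landau band. Composite fermions at half filling fall between these cases, since the field they see fluctuates in space but vanishes on average [2]. The simplest model of this situation is a lattice with a random flux through each plaquette.

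The model has a disputed history. Liu, Xie, Das Sarma and Zhang [3] inferred from transfer-matrix data a mobility edge, at $E_c\approx-3.0$ for maximal randomness, with exponent $\nu\approx4.5$. Other numerical work and the unitary sigma model indicated localization [4,5]. Furusaki's larger simulations [6] support the now prevailing view that only $E=0$ escapes localization, as in the chiral sigma model of Gade and Wegner [7]. Open strips of odd width are known to have a delocalized channel at $E=0$ [8]. Passing from such strips to the plane, however, requires an assumption about boundary conditions [6].

Much less has been proved. Nakamura established Lifshitz tails [9], and Klopp *et al.* obtained band-edge localization for fluxes that cancel in pairs [10]. For independent fluxes the strongest result we know is that of Erdős and Hasler [11]. They bound the mean number of levels of an $L\times L$ box in an interval $I$ by $C|I|L^8$, for $|E|>\sqrt8$, and deduce band-edge localization. They leave the extension to other energies open. Their flux density must be smooth and vanish near $0$ and $\pi$, which excludes the distributions used in Refs. [3,6]. Proofs of delocalization in a magnetic field rely on a jump in the Hall conductance [12], which is absent for a symmetric flux distribution. A recent preprint proving pure point spectrum for the 2D Anderson model [13] uses a symmetry of the scattering matrix that flux destroys.

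In this paper we treat the model of Ref. [3] analytically, in the infinite plane and without on-site disorder. We prove that:

(1) there is a critical energy $E_c\in(-4,0]$ such that all states with $|E|>|E_c|$ are localized and localization fails at $E_c$;

(2) the localization length diverges as $E\to E_c$;

(3) the band center is never localized;

(4) the density of states is bounded away from the band center;

(5) all of this holds for every amplitude of the randomness, and also with a weak average field.

The Hamiltonian on $\ell^2(\mathbb Z^2)$ is

$$
(H\psi)(x)=-\sum_{y\sim x}u_{xy}\psi(y),\qquad u_{yx}=\bar u_{xy},\quad |u_{xy}|=1. \tag{1}
$$

The plaquette fluxes $\phi\in(-\pi,\pi]$ are independent and identically distributed. We assume that their density with respect to $d\phi/2\pi$ is bounded by some $\rho$, and that its support contains $0$. This includes the uniform law on $[-\pi\phi_r,\pi\phi_r]$ for every $0<\phi_r\le1$, as well as small shifts of it, so result (5) needs no separate proof. Arbitrarily large regions with almost no flux occur, so the spectrum is almost surely $[-4,4]$.

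We apply an independent uniform gauge rotation at each site. The link phases are then stationary, and their restrictions to disjoint boxes are independent. The sublattice sign $\Gamma=(-1)^{x_1+x_2}$ satisfies $\Gamma H\Gamma=-H$.

We write $\langle\cdot\rangle$ for the disorder average, $(\cdot,\cdot)$ for the scalar product, and $|x|$ for the maximum norm. Put $\Lambda_L(x)=\{y:|y-x|\le L\}$ and $\Lambda_L=\Lambda_L(0)$. The restriction of $H$ to $\Lambda$ is $H_\Lambda$, and $G_\Lambda(E)=(H_\Lambda-E)^{-1}$. Constants $C,c>0$ may change from line to line, and $O(L^{-\infty})$ means smaller than every inverse power of $L$.

We call an energy $E$ *localized* if, for some open interval $I\ni E$ and some $\zeta\in(0,1)$,

$$
\langle Q_I(x)\rangle\le Ce^{-|x|^\zeta},\qquad
Q_I(x)=\sup_{|f|\le1}\big|(\delta_x,f(H)1_I(H)\delta_0)\big|. \tag{2}
$$

The choice $f(\lambda)=e^{-it\lambda}$ shows that this is a form of dynamical localization. The localized energies form an open set, symmetric under $E\to-E$.

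To define a length, we ask how large a solution can be at the center of a box. Consider all $\psi$ that solve $(H-E)\psi=0$ on $\Lambda_L(x)$ and satisfy $|\psi|\le1$ on that box and its outer neighbors. Set

$$
a_L(x,E)=\max_\psi|\psi(x)|=\min_g\|\delta_x-(H-E)g\|_1 , \tag{3}
$$

where $g$ is supported in $\Lambda_L(x)$. The second equality is finite-dimensional $\ell^1$–$\ell^\infty$ duality. The number $a_L\in[0,1]$ depends only on the fluxes in the box and involves no boundary condition. With $A_L(E)=\langle a_L(0,E)\rangle$, we define a finite-size localization length in the spirit of Ref. [14]:

$$
\xi(E)=\inf\{\ell\in\mathbb N:\ A_L(E)\le L^{-7}\text{ for all }L\ge\ell\}. \tag{4}
$$

For a purely exponential $A_L$, this is the decay length up to a logarithmic factor.

The precise form of result (1) is as follows. *An energy is localized if and only if $\xi(E)<\infty$. There is a lowest energy $E_c$ that is not localized, and $-4<E_c\le0$. For $|E|>|E_c|$, Eq. (2) holds for every $\zeta<1$, and the spectrum is almost surely pure point with exponentially decaying eigenfunctions.*

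Result (2) states that, *for $E$ close enough to $E_c$,*

$$
\xi(E)\ge
\begin{cases}|E-E_c|^{-1/11},&E_c<0,\\ c\ln(1/|E|),&E_c=0.\end{cases} \tag{5}
$$

Result (3) states that *$E=0$ is not localized, and that for every $L\ge1$*

$$
\operatorname{Prob}\{a_L(0,0)=1\}\ge\frac1{24L(L+2)}. \tag{6}
$$

Result (4) states that *there are constants $C,N$ such that, for every sufficiently large square $\Lambda$ and every interval $I$,*

$$
\langle\operatorname{Tr}1_I(H_\Lambda)\rangle\le C\,|\Lambda|\,|I|\operatorname{dist}(I,0)^{-N}. \tag{7}
$$

In particular, the density of states at $E\neq0$ is at most $C|E|^{-N}$.

We will twice average over the phase $\theta_b$ of a single link $b$. Changing this phase shifts the two adjacent fluxes by opposite amounts. Their joint law is at most $\rho^2$ times the uniform law, which is invariant under that shift. Hence

$$
\langle FX\rangle\le\rho^2\langle F\rangle\,\sup\int_0^{2\pi}X\,\frac{d\theta_b}{2\pi} \tag{8}
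$$

for any gauge-invariant $X\ge0$ and any $F\ge0$ depending only on the other fluxes. The supremum is over the other link phases.

**We first prove the bound on the density of states.** Following Erdős and Hasler [11], we use the fact that a level moves with the flux when its eigenfunction carries a current. The current on $b=(x,y)$ is

$$
J_b(\psi)=2\operatorname{Im}[\bar\psi(x)u_{xy}\psi(y)]=(\psi,\partial_{\theta_b}H_\Lambda\,\psi).
$$

Choose the eigenvalues $\lambda_j(\theta_b)$ of $H_\Lambda$ to be analytic in $\theta_b$. On each eigenspace the derivatives $\lambda_j'$ are the eigenvalues of the compression of $\partial_{\theta_b}H_\Lambda$. Every orthonormal eigenbasis therefore satisfies

$$
\sum_{\lambda_j\in I}|J_b(\psi_j)|\le X_b:=\sum_{\lambda_j\in I}|\lambda_j'|.
$$

The function $\det(H_\Lambda-\lambda)=\prod_j(\lambda_j-\lambda)$ is a trigonometric polynomial of degree at most one in $\theta_b$. Except for finitely many $\lambda$, it has at most two zeros per period, counted with multiplicity. The branches $\lambda_j$ thus pass through almost every energy at most twice in total, so

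$$
\int_0^{2\pi}X_b\,d\theta_b\le2|I|. \tag{9}
$$

It remains to bound currents from below. We need the familiar cone property of lattice equations. Let $e,e'$ be orthogonal unit lattice vectors and let $|E|\le4$. The eigenvalue equation at $y+e$ shows that

$$
|\psi(y')|\ge|\psi(y)|/7\quad\text{for some }y'\in\{y+e,\ y+2e,\ y+e\pm e'\}. \tag{10}
$$

Fix a large absolute constant $R$. For $x\in\Lambda$ put $D=\Lambda\cap\Lambda_{R+1}(x)$. A *local solution* is a function on $D$ satisfying $(H_\Lambda-E)\psi=0$ on $\Lambda\cap\Lambda_R(x)$. Let $B_x$ be the set of link configurations on $D$ that admit a local solution with $0<|E|\le4$, with $\psi(x)\ne0$, and with zero current on every link. This set is semialgebraic and gauge invariant. We claim that *$B_x$ has positive codimension.*

To see this, fix the support $S$ of such a solution. On links within $S$, vanishing current means

$$
\bar\psi(y)u_{yz}\psi(z)=s_{yz}|\psi(y)||\psi(z)|,\qquad s_{yz}=\pm1.
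$$

Fix these signs too. There are finitely many choices of $S$ and $s$, so it suffices to treat one.

Let $S_r=S\cap\Lambda_r(x)$ and $n_r=|S_r|$. Iterating Eq. (10) toward a distant side of $\Lambda$ gives $n_r\ge r/2$. Also $n_r\le(2r+1)^2$, so $n_r$ cannot grow exponentially. Put $\epsilon=10^{-3}$. For $R$ large enough there is then an $r\le R-2$ with

$$
n_r\ge1/\epsilon,\qquad n_{r+2}\le(1+\epsilon)n_r .
$$

We count the real parameters in $(E,\psi|_{S_{r+2}})$. At $y\in S_r$ the eigenvalue equation reads

$$
E|\psi(y)|=-\sum_{z\in S,\ z\sim y}s_{yz}|\psi(z)|.
$$

Since $E\neq0$, the moduli on the more populated sublattice of $S_r$ are determined by those on the other sublattice. The parameters therefore range over a set of dimension at most

$$
1+2n_{r+2}-\tfrac12n_r\le1+(\tfrac32+2\epsilon)n_r. \tag{11}
$$

Now fix these parameters and count the conditions on the link phases. Each link within $S_{r+2}$ has its phase determined. Next let $w\in\Lambda\setminus S$ be adjacent to $S_r$, with $k$ neighbors in $S$. The equation at $w$ says that $k$ complex numbers of prescribed nonzero lengths sum to zero. This is impossible for $k=1$. For $k=2,3,4$ it confines the $k$ phases to a set of dimension at most $1,1,2$, respectively. The codimension is thus at least $k/2$. These conditions involve disjoint sets of links, so their total codimension is at least $\frac12\sum_{y\in S_r}\deg_\Lambda y$.

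The degree is 4 at interior sites of $\Lambda$, 3 on its sides, and 2 at its corners. Take a site of $S_r$ on a side, neither at nor next to a corner. Its inward neighbor either belongs to $S$ or has a second neighbor in $S$, and that second neighbor is interior. Hence all but 12 sites of $S_r$ lie within two steps of an interior site of $S_{r+2}$. There are 13 sites within two steps of a given site, so $S_r$ contains at least $(n_r-12)/13-\epsilon n_r$ interior sites. The codimension is therefore at least

$$
\tfrac32n_r+\tfrac12\big[(n_r-12)/13-\epsilon n_r-4\big].
$$

This exceeds Eq. (11). A semialgebraic family has dimension at most that of its base plus that of its largest fiber, and projection does not increase dimension [15]. The claim follows.

Let $h_x$ be the Euclidean distance from the link configuration on $D$ to $B_x$, with $h_x=1$ if $B_x$ is empty. It depends only on the fluxes in $D$. The $s$-neighborhood of a semialgebraic subset of positive codimension in a torus has volume $O(s)$ [16]. The link phases on $D$ have a bounded joint density, so $\operatorname{Prob}\{h_x<s\}\le Cs$ and

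$$
\langle h_x^{-1/2}\rangle\le C. \tag{12}
$$

We now apply the Łojasiewicz inequality [15]. It states that if $f_1,f_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $f_2$ vanishes wherever $f_1$ does, then $|f_2|^N\le C|f_1|$ for some integer $N\geq1$. Take the set of triples $(u,E,\psi)$ in which $\psi$ is a local solution, $|\psi|\le1$ and $|E|\le4$. Take $f_1=\sum_b|J_b(\psi)|$ and $f_2=Eh_x|\psi(x)|$. After rescaling, every local solution with $|\psi|\le m$ obeys

$$
\sum_{b\subset D}|J_b(\psi)|\ge c\,m^2\big(|E|\,h_x\,|\psi(x)|/m\big)^N. \tag{13}
$$

Only finitely many local geometries occur, so the constants in Eqs. (12) and (13) can be chosen independent of $x$ and $\Lambda$.

The factor $h_x^{-N}$ need not be integrable. We overcome this by using Eq. (13) in several places at once. Let $\psi$ be a normalized eigenfunction, and put $R'=4N(2R+5)+R+2$ and $K^2=2|\Lambda_{R'}|$. Call $x$ *regular* if $|\psi|\le K|\psi(x)|$ on $\Lambda_{R'}(x)$. The other sites carry weight at most $|\Lambda_{R'}|/K^2=1/2$.

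Start from a regular $x$, iterate Eq. (10), and keep every $(2R+5)$th site. This gives sites $x_0,\dots,x_{2N}$ with $|\psi(x_i)|\ge c|\psi(x)|$, whose boxes $\Lambda_{R+2}(x_i)$ are disjoint and lie in $\Lambda_{R'}(x)$. Relabel them so that $h_{x_0}$ is the largest. Then $h_{x_0}^{-N}\le\prod_{i=1}^{2N}h_{x_i}^{-1/2}$. Equation (13) at $x_0$, with $m=K|\psi(x)|$, gives

$$
|\psi(x)|^2\le C|E|^{-N}\sum_{(x_i)}\ \prod_{i=1}^{2N}h_{x_i}^{-1/2}\sum_{b\subset\Lambda\cap\Lambda_{R+1}(x_0)}|J_b(\psi)|. \tag{14}
$$

The first sum runs over all tuples in $\Lambda$ with disjoint boxes as above. Their number is bounded.

Sum Eq. (14) over the regular sites and over the eigenfunctions with energy in $I$. The left side is at least $\frac12\operatorname{Tr}1_I(H_\Lambda)$. On the right, extend the sum to all $x\in\Lambda$ and bound the summed currents by $X_b$. The factors $h_{x_i}$ with $i\ge1$ are independent of one another and of the two fluxes next to $b$. By Eqs. (8), (9) and (12), each of the $O(|\Lambda|)$ terms has average at most $C|I|\operatorname{dist}(I,0)^{-N}$. This proves Eq. (7).

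**We now turn to the band center**, beginning with Eq. (6). The principle that a symmetry holding only on average can obstruct localization comes from work on statistical topological insulators [17] and on disordered Lieb–Schultz–Mattis constraints [18]. The index below is the usual one for chiral chains [19]. Our task is to turn these ideas into a bound for a box in the plane.

Let $M=2L+3$, which is odd, and roll the plane into a helical cylinder by $n=x_1+Mx_2$. This gives a chain with hopping from $n$ to $n\pm1$ and $n\pm M$. It has no lateral edges, and $\Gamma=(-1)^n$ still anticommutes with $H$.

Let $\phi_n$ be the flux through the plaquette $(n,n+1,n+1+M,n+M)$. The sequence $(\phi_n)$ determines $H$ up to gauge and up to a phase $e^{i\alpha}$ multiplying every $u_{n,n+M}$. A box of radius $L$ and its outer neighbors embed in the cylinder, so $a(n):=a_L(n,0)$ is defined. It does not depend on $\alpha$. It depends on distinct members of a window of $T=4L(L+2)$ consecutive fluxes.

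We use only sequences in which finitely many different windows occur. Call such a sequence *screened* if $a(n)<1$ for every $n$. In that case $H$ is invertible on $\ell^1(\mathbb Z)$. Indeed, the minimizers in Eq. (3) form the columns of a bounded operator $\mathcal G$ with $\|1-H\mathcal G\|\le\sup_na(n)<1$, so $H$ is onto. A bounded zero mode obeys $\|\psi\|_\infty\le\sup_na(n)\|\psi\|_\infty$, so $H$ is also injective.

Let $V$ be the space of all solutions of $H\psi=0$ on the chain. A solution is fixed by $2M$ arbitrary consecutive values. Thus $\dim V=2M$ and $\operatorname{tr}_V\Gamma=0$. Let $V_\pm$ consist of the solutions that are summable at $\pm\infty$. Both subspaces are invariant under $\Gamma$. For a screened sequence, define

$$
P\psi=1_{n\le0}\,\psi+H^{-1}\big[H(1_{n>0}\,\psi)\big],
$$

where $H^{-1}$ is the inverse on $\ell^1$ and the bracket has finite support. Then $P\psi\in V_+$ and $\psi-P\psi\in V_-$. Injectivity gives $V_+\cap V_-=0$, so $V=V_+\oplus V_-$.

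The Wronskian $(\psi,[H,1_{n>k}]\chi)$ of two solutions is independent of $k$. It is also nondegenerate. For the vector $[H,1_{n>k}]\chi=H(1_{n>k}\chi)$ is supported on $2M$ consecutive sites, where $\psi$ is arbitrary. If that vector vanishes, then $1_{n>k}\chi$ is a solution vanishing on a half line, so $\chi=0$.

Letting $k\to\pm\infty$ shows that the Wronskian vanishes on $V_+$ and on $V_-$. Each therefore has dimension at most $M$, and hence exactly $M$. It follows that

$$
\kappa=\operatorname{tr}_{V_+}\Gamma=-\operatorname{tr}_{V_-}\Gamma \tag{15}
$$

is an *odd* integer.

Since $\kappa=\operatorname{tr}_V(\Gamma P)$ is continuous in $\alpha$, it is independent of $\alpha$. Equation (15) then shows that two screened sequences have the same $\kappa$ if they agree far to the right, and also if they agree far to the left. A shift by one site exchanges the sublattices and reverses the sign of $\kappa$.

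Draw two independent random words, each consisting of $T$ fluxes. Form the two periodic sequences that they generate. Form also a third sequence, equal to the first for $n<0$ and to the second for $n\ge0$. In all three, each window consists of independent fluxes. Each $a(n)$ therefore equals 1 with the planar probability $p=\operatorname{Prob}\{a_L(0,0)=1\}$.

At most $3T$ windows need checking, so all three sequences are screened with probability at least $1-3Tp$. On that event the third sequence forces the first two to have equal indices. But the first two are independent, and by the shift symmetry each sign of $\kappa$ has probability at most $1/2$. They are thus both screened with equal signs with probability at most $1/2$. Hence $1-3Tp\le1/2$, which is Eq. (6).

**We next translate Eq. (6) into a statement about the infinite plane.** Let $\mu$ be the spectral measure of $\delta_0$, and let $g=(H-E-i\eta)^{-1}\delta_0$. For $\Lambda=\Lambda_L$,

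$$
\delta_0-(H-E)1_\Lambda g=-i\eta1_\Lambda g-[H,1_\Lambda]g .
$$

The spectral theorem gives $\eta^2\|g\|_2^2\le\mu([E-\sqrt\eta,E+\sqrt\eta])+\eta$. Equation (3) then yields

$$
a_L(0,E)\le(2L+1)\big\{\mu([E-\sqrt\eta,E+\sqrt\eta])+\eta\big\}^{1/2}+2\sum_{|y|=L,L+1}|g(y)|. \tag{16}
$$

Almost surely $H$ has no kernel, by the argument of Delyon and Souillard [20]. A zero mode is determined inside $\Lambda_L$ by its values on the two outer layers. Hence $\operatorname{Tr}[1_{\Lambda_L}1_{\{0\}}(H)]\le CL$, and stationarity gives $\langle\mu(\{0\})\rangle=0$.

Letting $\eta\downarrow0$ in Eq. (16), we obtain

$$
\operatorname{Prob}\Big\{\liminf_{\eta\downarrow0}\sum_{|y|=L,L+1}\big|(H-i\eta)^{-1}(y,0)\big|\ge\tfrac12\Big\}\ge\frac1{24L(L+2)}. \tag{17}
$$

No fractional moment of the zero-energy Green's function can therefore decay faster than $|y|^{-3}$.

Equation (16) has a second consequence. Suppose that $E$ is localized, and take $\eta=\exp(-L^\zeta/2)$. Split $(\lambda-E-i\eta)^{-1}$ with a smooth cutoff that is supported in $I$ and equals 1 near $E$. The inner part contributes at most $Q_I(y)/\eta$ to $|g(y)|$. The outer part is smooth uniformly in $\eta$. On $[-4,4]$ it lies within $O(L^{-\infty})$ of a polynomial of degree less than $L$, and such a polynomial in $H$ does not connect $0$ to $y$. The last term of Eq. (16) thus has average $O(L^{-\infty})$. We conclude that, *at a localized energy,*

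$$
\big\langle\mu([E-e^{-t},E+e^{-t}])\big\rangle=O(t^{-\infty})\quad\Longrightarrow\quad A_L(E)=O(L^{-\infty}). \tag{18}
$$

For $E\ne0$ the hypothesis follows from Eq. (7).

**We now show that $E=0$ is not localized.** Equation (6) alone does not imply this, because it could be caused by well-localized states with extremely small energies. We exclude that possibility in two steps. Put $\eta=e^{-t}$, $\Pi=1_{[-\eta,\eta]}(H)$ and $m(x)=(\delta_x,\Pi\delta_x)$.

The first step shows that such states rarely occupy both ends of a link:

$$
\big\langle\sqrt{m(x)m(y)}\big\rangle\le\pi\rho^2\eta\qquad(x\sim y). \tag{19}
$$

Let $G=(H-i\eta)^{-1}$, so that $\Gamma G\Gamma=-G^\dagger$. By this symmetry and the Schur complement formula, the inverse of the $2\times2$ block of $G$ on $\{x,y\}$ has the form

$$
-\begin{pmatrix}i\beta_1&u_{xy}+w\\ \bar u_{xy}+\bar w&i\beta_2\end{pmatrix}.
$$

Here $\beta_1,\beta_2>0$ and $w\in\mathbb C$ do not depend on $u_{xy}$. With $s=\sqrt{\beta_1\beta_2}$, inversion gives

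$$
\sqrt{\operatorname{Im}G_{xx}\operatorname{Im}G_{yy}}=\frac{s}{s^2+|u_{xy}+w|^2}.
$$

Measure the phase $\theta\in[-\pi,\pi]$ of $u_{xy}$ from a point of the unit circle nearest to $-w$. Then $|u_{xy}+w|\ge|\theta|/\pi$, so the phase average of the right side is at most $\pi/2$. Since $m(x)\le2\eta\operatorname{Im}G_{xx}$, Eq. (8) gives Eq. (19).

The second step shows that localized states near zero energy would have to occupy both ends of some link. Suppose that Eq. (2) holds with $0\in I$. Take $t$ large, and set $r=\lceil\sqrt t\rceil$ and $\ell=\lceil(2t)^{1/\zeta}\rceil$. By Markov's inequality, outside an event of probability $O(t^{-\infty})$,

$$
Q_I(y)\le e^{-|y|^\zeta/2}\ \text{ for all }|y|>r,\qquad
\sqrt{m(x)m(y)}\le\eta^{1/2}\ \text{ on all links of }\Lambda_\ell. \tag{20}
$$

Fix $q>0$. We claim that Eq. (20) forces $m(0)\le t^{-q}$ for large $t$.

Suppose instead that $m(0)>t^{-q}$, and put $\psi=\Pi\delta_0$ and $\chi=\operatorname{sgn}(H)\Pi\delta_0$. These live on the even and odd sublattices, respectively. Since $H$ has no kernel, both have squared norm $m(0)$. Each $f\in\{\psi,\chi\}$ satisfies

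$$
|Hf|\le\eta,\qquad |f(y)|^2\le m(y),\qquad |f(y)|\le Q_I(y).
$$

In particular $|f|\le\eta$ outside $\Lambda_\ell$. We have $\psi(0)=m(0)>t^{-q}$. The weight of $\chi$ outside $\Lambda_r$ is $O(t^{-\infty})$, so some odd site $z\in\Lambda_r$ has $|\chi(z)|\ge t^{-q-1}$.

We construct paths along which $f$ stays large. Let $d,d'$ be orthogonal vectors of the form $(\pm1,\pm1)$. The sites $y$, $y+d$, $y+d'$ and $y+d+d'$ are the four neighbors of one site. Because all hoppings have modulus one,

$$
|f(y)|-|f(y+d)|\le|f(y+d')|+|f(y+d+d')|+\eta. \tag{21}
$$

Start at a site where $|f|=A\ge\eta^{1/8}$ and move in direction $d$. Within $2\ell+1$ steps $|f|$ falls below $A/2$ for the first time. One of the steps up to that moment lowers it by at least $A/(4\ell+2)$. Stop just before that step. By Eq. (21), a step $d'$ or $d+d'$ from there reaches a site with $|f|\ge A/(10\ell)$.

Call this whole move a *stage*. It advances by exactly one unit of $d'$, never moves against $d$, and visits only sites with $|f|\ge A/(10\ell)$. Starting from amplitude at least $t^{-q-1}$, any $2r+2$ stages keep the amplitude above

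$$
t^{-q-1}(10\ell)^{-2r-2}=e^{-O(\sqrt t\,\ln t)}>\eta^{1/8}. \tag{22}
$$

That many stages can therefore be carried out.

Use the coordinates $X=x_1+x_2$ and $Y=x_1-x_2$. Both are even on the even sublattice and odd on the odd one. Neighbors differ by $(\pm1,\pm1)$, and $d,d'$ become axis vectors of length 2. After reflections we may assume $z=(X_0,Y_0)$ with $0<X_0,Y_0\le2r$.

Follow $\psi$ from the origin for $r+1$ stages with $d=(0,2)$, $d'=(2,0)$, and then for $r+1$ stages with $d$ and $d'$ exchanged. The resulting polygonal path is nondecreasing in both coordinates and ends with $X>X_0$ and $Y>Y_0$. It therefore meets the line $X=X_0$ at some $Y\ge Y_0$, or the line $Y=Y_0$ at some $X\ge X_0$. Exchanging the coordinates if necessary, assume the former.

Now follow $\chi$ from $z$ for $r+1$ stages with $d=(0,2)$, $d'=(-2,0)$. This path meets the line $X=0$ at some $Y\ge Y_0>0$. The two paths traverse the strip $0\le X\le X_0$ with their endpoints in opposite order, so they intersect.

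The intersection point is within distance 1, in the maximum norm for $(X,Y)$, of a vertex of each path. The coordinates of these two vertices differ by odd integers of size at most 2, so the vertices are neighbors. By Eq. (22) both lie in $\Lambda_\ell$, and on the link joining them $\sqrt{m(x)m(y)}>\eta^{1/4}$. This contradicts Eq. (20) and proves the claim.

Since $q$ was arbitrary, $\langle m(0)\rangle=O(t^{-\infty})$. Equation (18) then gives $A_L(0)=O(L^{-\infty})$, which contradicts Eq. (6). This completes the proof of result (3).

**We can now establish the critical energy.** We use the bootstrap multiscale theorem of Germinet and Klein [21] in its lattice form. It applies to a bounded ergodic nearest-neighbor Hamiltonian whose restrictions to disjoint boxes are independent, and which near $E$ has a Wegner estimate linear in volume and energy width. Let $\Lambda$ be a box of side $6L$. Let $1_{\rm in}$ project on the concentric box of side $2L$, and $1_{\rm out}$ on the boundary layer of $\Lambda$. Suppose that, for one sufficiently large $L$,

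$$
\operatorname{Prob}\big\{\|1_{\rm in}G_\Lambda(E)1_{\rm out}\|\le(6L)^{-5/2}\big\}>1-841^{-2}. \tag{23}
$$

The theorem states that near $E$ the spectrum is then almost surely pure point with exponentially decaying eigenfunctions, and that Eq. (2) holds for all $\zeta<1$. By Eq. (7), it is available at every $E\ne0$.

For a unit vector $v$, the function $G_\Lambda(E)1_{\rm out}v$ is bounded by $\|G_\Lambda(E)\|$ and solves the eigenvalue equation off the boundary layer. Hence

$$
\|1_{\rm in}G_\Lambda(E)1_{\rm out}\|\le\|G_\Lambda(E)\|\sum_{x\in\Lambda_L}a_L(x,E).
$$

Equation (7) also gives, locally uniformly in $E\ne0$,

$$
\operatorname{Prob}\{\|G_\Lambda(E)\|>s\}\le C|\Lambda|/s. \tag{24}
$$

If $A_L(E)\le2L^{-7}$, these bounds and Markov's inequality make the norm in Eq. (23) at most $CL^{-3}$ with the required probability. Thus *an energy $E\ne0$ is localized, with all the conclusions of the theorem, if $A_L(E)\le2L^{-7}$ for arbitrarily large $L$.* Conversely, Eq. (18) gives $A_L(E)=O(L^{-\infty})$ at every localized $E\ne0$. At $E=0$ localization fails, and $\xi(0)=\infty$ by Eq. (6). Localization is therefore equivalent to $\xi<\infty$ at every energy.

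At the band edge we use a Lifshitz-tail argument of the usual kind [9]. Choose $\phi_0>0$ with $\operatorname{Prob}\{|\phi|\ge\phi_0\}\ge1/2$, and tile the plane by cells of side $l=\lceil L^{1/4}\rceil$. With probability $1-O(L^{-\infty})$, every cell meeting $\Lambda_L$ contains a plaquette with $|\phi|\ge\phi_0$. Each site $x$ of such a cell lies on a closed path of length $O(l)$ within the cell that goes to this plaquette, circles it, and returns. In the form

$$
(f,(H+4)f)=\sum_{\text{links}}|f(y)-u_{yz}f(z)|^2,
$$

the Cauchy–Schwarz inequality along that path shows that the cell contributes at least $c|f(x)|^2/l$. Averaging over the $l^2$ sites of each cell gives $H_{\Lambda_L}+4\ge cl^{-3}$. The sublattice symmetry then gives $\|H_{\Lambda_L}\|\le4-cl^{-3}$.

A solution on $\Lambda_L$ obeys $\psi(0)=((H_{\Lambda_L}/E)^L\delta_0,\psi)$. For $|E|\ge4$ it follows that $a_L(0,E)\le(2L+1)e^{-cL^{1/4}}$ on the event above. Every $|E|\ge4$ is therefore localized. The energies that are not localized form a closed symmetric subset of $(-4,4)$ containing $0$. Its minimum is $E_c$, and result (1) is proved.

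**It remains to prove that $\xi$ diverges.** Suppose first that $E_c<0$. The criterion above implies $A_L(E_c)>2L^{-7}$ for all large $L$. If $\psi$ solves the equation on $\Lambda_L$ at $E_c$, then

$$
\psi+(E-E_c)G_{\Lambda_L}(E)1_{\Lambda_L}\psi
$$

solves it at $E$. For $|\psi|\le1$ the correction is bounded by $\varepsilon=(2L+1)|E-E_c|\,\|G_{\Lambda_L}(E)\|$. Hence

$$
a_L(0,E)\ge a_L(0,E_c)-\min(1,2\varepsilon).
$$

Take $L=\lfloor|E-E_c|^{-1/11}\rfloor$. Integrating Eq. (24) gives $\langle\min(1,2\varepsilon)\rangle=O(L^{-8}\ln L)$. Thus $A_L(E)>L^{-7}$ and $\xi(E)\ge L+1$, which is the first line of Eq. (5).

Near $E=0$, take a zero-energy solution with $|\psi|\le1$. Keep its values on the two leftmost columns and on the top and bottom boundary rows, and solve the equation at energy $E$ column by column. The solution changes by at most $C^L|E|$. By Eq. (6),

$$
A_L(E)\ge\frac1{24L(L+2)}-2C^L|E|.
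$$

For $L=\lfloor c\ln(1/|E|)\rfloor$, with $c$ and $|E|$ small, this exceeds $L^{-7}$. This proves the second line of Eq. (5), which in fact holds near $E=0$ whatever the value of $E_c$.

The last argument also allows an on-site potential bounded by $W/2$, whether independent of the flux or correlated with it as in Ref. [3]. It then gives $\xi\ge c\ln[1/(|E|+W)]$ for small $|E|+W$.

We return finally to the disagreement in the literature. Our results prove the qualitative claim of Ref. [3] that, without on-site disorder, a localized region at each band edge ends at an energy where the localization length diverges. They exclude localization of the whole band in the sense of Eq. (2). They also establish the band-center anomaly inferred in Refs. [6–8] directly in the plane.

They do not locate $E_c$, and they lend no support to the values $E_c\approx-3.0$ and $\nu\approx4.5$. The failure of Eq. (2) does not by itself imply continuous spectrum or a metallic phase. Everything proved here is consistent with $E_c=0$, as Ref. [6] suggests, and the singular factor in Eq. (7) leaves room for the divergent density of states predicted in Ref. [7]. The remaining question now has an exact finite-size form: $E_c=0$ if and only if, for every $E\ne0$, the inequality $A_L(E)\le L^{-7}$ holds for arbitrarily large $L$.

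---

[1] E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[2] B. I. Halperin, P. A. Lee and N. Read, Phys. Rev. B **47**, 7312 (1993); V. Kalmeyer and S. C. Zhang, Phys. Rev. B **46**, 9889 (1992).

[3] D. Z. Liu, X. C. Xie, S. Das Sarma and S. C. Zhang, Phys. Rev. B **52**, 5858 (1995); cond-mat/9409033.

[4] T. Sugiyama and N. Nagaosa, Phys. Rev. Lett. **70**, 1980 (1993).

[5] A. G. Aronov, A. D. Mirlin and P. Wölfle, Phys. Rev. B **49**, 16609 (1994).

[6] A. Furusaki, Phys. Rev. Lett. **82**, 604 (1999).

[7] R. Gade and F. Wegner, Nucl. Phys. B **360**, 213 (1991); R. Gade, Nucl. Phys. B **398**, 499 (1993).

[8] J. Miller and J. Wang, Phys. Rev. Lett. **76**, 1461 (1996); P. W. Brouwer, C. Mudry, B. D. Simons and A. Altland, Phys. Rev. Lett. **81**, 862 (1998).

[9] S. Nakamura, Ann. Henri Poincaré **1**, 823 (2000).

[10] F. Klopp, S. Nakamura, F. Nakano and Y. Nomura, Ann. Henri Poincaré **4**, 795 (2003).

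[11] L. Erdős and D. Hasler, *Anderson localization for random magnetic Laplacian on $\mathbb Z^2$*, arXiv:1101.2139.

[12] F. Germinet, A. Klein and J. H. Schenker, Ann. Math. **166**, 215 (2007); S. Becker and R. Han, arXiv:2004.06189.

[13] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint (2026), github.com/openai/math.

[14] J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, Phys. Rev. Lett. **57**, 2999 (1986).

[15] J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry* (Springer, 1998), Secs. 2.6, 2.8 and 9.3.

[16] Y. Yomdin and G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Mathematics **1834** (Springer, 2004), Ch. 5.

[17] L. Fu and C. L. Kane, Phys. Rev. Lett. **109**, 246605 (2012); I. C. Fulga, B. van Heck, J. M. Edge and A. R. Akhmerov, Phys. Rev. B **89**, 155424 (2014).

[18] I. Kimchi, A. Nahum and T. Senthil, Phys. Rev. X **8**, 031028 (2018); R. Ma and C. Wang, arXiv:2209.02723, where a related cut-and-translate argument is given for spin chains; Y. Panahi, S. Sahu, N. Manjunath and C. Wang, arXiv:2602.02648.

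[19] G. M. Graf and J. Shapiro, Commun. Math. Phys. **363**, 829 (2018).

[20] F. Delyon and B. Souillard, Commun. Math. Phys. **94**, 289 (1984).

[21] F. Germinet and A. Klein, Commun. Math. Phys. **222**, 415 (2001); A. Klein, *Multiscale analysis and localization of random operators*, arXiv:0708.2292, Secs. 4–6.
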